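\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[proposition]{Notation}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ba}{\mathsf B}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\wh}{\widehat}

\begin{document}

\title[The quantum border of Arnold diffusion]{The quantum border of Arnold diffusion via normalization in Banach scales}
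\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quantization of an analytic perturbation, of size $\eps$, of a convex integrable Hamiltonian with $n\ge3$ degrees of freedom. We prove that quantum mechanics suppresses Arnold diffusion when the Planck constant, assumed small, is larger than $\exp(-\eps^{-a})$ with $a<\frac1{2(n-2)}$. Outside an exponentially small set of Bloch parameters, every eigenfunction of bounded energy is concentrated in a small ball of action space, and the actions are stable for all times. For wave packets in a periodic medium there is no exceptional set. The exponent is optimal: we construct analytic perturbations of size $O(|\log\hbar|^{-2(n-2)})$ under which the actions of a coherent state drift by a quantity of order one.
\end{abstract}

\maketitle

\section{Introduction}

The oldest question of perturbation theory is whether the actions of an integrable system stay close to their initial values when the system is slightly perturbed. Its quantum counterpart is whether quantum numbers survive a perturbation. Normal forms hardly distinguish between the two questions. The quantum series tends term by term to the classical one \cite{GP}. Paul and Sauzin \cite{PS} obtained both from a single normalization scheme in Banach scale Lie algebras, and showed that they differ by $O(\hbar^2)$ at each order. But a truncated normal form has a remainder, so by itself it describes neither the motion for all times nor the true eigenfunctions.

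In classical mechanics the remainder can prevail. For $h(I)+f(I,\theta)$ with $n\ge3$ degrees of freedom, $h$ convex and $f$ analytic of size $\eps$, the actions are stable during an exponentially long time \cite{Nek}, after which they may drift far away \cite{Ar}. Physicists have long predicted that quantization suppresses this \emph{Arnold diffusion} unless $\hbar$ is extremely small \cite{Sh,LW,DIM}, and the transition has been observed numerically \cite{SBK}. To our knowledge, the suppression had not been proved and the border had not been located.

The present article does both. Its framework consists of
\begin{itemize}
\item a convex analytic Hamiltonian $h(I)$, $I\in\R^n$,
\item an arbitrary analytic perturbation $f(I,\theta)$ of size $\eps$, $\theta\in\T^n=\R^n/2\pi\Z^n$,
\item the Weyl quantization of $h+f$, either on the torus with a Bloch parameter (or magnetic flux) $k\in[0,1]^n$, or on $\R^n$.
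\end{itemize}
The results are summarized in the next table, where $\eps$ and $\hbar$ are small and
\[
a_*=\frac1{2(n-2)}.
\]

\begin{center}\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|l|}
\hline
Planck constant & Perturbation & Actions & \\ \hline\hline
$\hbar\ge\exp(-\eps^{-a})$, $a<a_*$ & every $f$ & stable for all times & Theorems \ref{thm1}, \ref{thm2}\\ \hline
$0<\hbar\le\exp(-C\eps^{-a_*})$ & some $f$ & drift of order one & Theorem \ref{thm3}\\ \hline
$\hbar=0$ & some $f$ & drift of order one & \cite{Ar,Be,Zh}\\ \hline
\end{tabular}
\end{center}
\medskip

Earlier rigorous results are of a different nature. Perturbative estimates of Nekhoroshev type which are uniform in $\hbar$ go back to \cite{BV}, and the search for quantum versions of Nekhoroshev's theorem and of Arnold diffusion is discussed in \cite{KN}. Nekhoroshev's geometry is used in \cite{BLM,BL} at high energy, which amounts to $\eps$ being a power of $\hbar$. In that regime, a confinement of the momentum during polynomial times appears in \cite[Theorem D.1]{GE}. For fixed $\eps$, KAM tori carry quasimodes \cite{Pop} and, in dimension two and for almost every value of a parameter, a positive part of the mass of true eigenfunctions \cite{GH}. Here $\eps$ may be as large as a power of $1/|\log\hbar|$, time is unbounded, and all eigenfunctions are treated, including those living in the resonant and chaotic zones.

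Let us describe the proof of stability. Its first half is a quantum version of the best classical theory. We construct local normal forms in a Banach scale modelled on that of \cite{PS}, by the iteration of Neishtadt \cite{Nei} and P\"oschel \cite{Po}. Following Lochak \cite{Lo}, we use them to trap states near periodic tori. Following Bounemoura--Marco \cite{BM} and Zhang--Zhang \cite{ZZ}, we show that a drift has to cross resonant walls, every point of which is trapped. This gives stability up to a time $T=\exp(\eps^{-a_1})$, for any $a_1<a_*$.

The second half has no classical counterpart. Under our assumption, $T$ exceeds every power of $1/\hbar$. Heuristically, nothing new happens once the evolution has resolved the individual levels \cite{CIS}. However, two levels may be arbitrarily close, and a state can then tunnel between distant actions. We do not bound level spacings from below. Instead we observe that the sum of the $m$ lowest eigenvalues is a periodic and semiconcave function of $k$. This forces, for most $k$, all states in a very short energy window to have almost the same mean velocity (Proposition \ref{flux}). Finite time stability then shows that they all sit near one value of the actions. Sensitivity to boundary conditions is an old test of localization \cite{ET}, and related arguments on the motion of eigenvalues are used in \cite{DE,GH}.

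The article has two parts. The first one contains the setting (Section \ref{setting}), the general result (Section \ref{general}) and its proof (Section \ref{proof}). The second one treats periodic media (Section \ref{media}) and diffusion beyond the border (Section \ref{diffusion}). Four appendices contain technical lemmas. Only textbook results are used without proof.

\vspace{1cm}
\centerline{\Large\sc Perpetual stability of the quantum actions}

\section{Quantized near-integrable systems}\label{setting}

Let $n\ge3$ and $s>0$. We make the following assumptions.
\begin{enumerate}
\item The function $h\colon\R^n\to\R$ extends holomorphically to $\{|\Im I|<s\}$, with bounded Hessian there, and $h''\ge c_0\,\mathrm{Id}$ on $\R^n$ for some $c_0>0$.
\item The function $f=\sum_{p\in\Z^n}f_p(I)e^{ip\cdot\theta}$ is real on $\R^n\times\T^n$ and has a bounded holomorphic extension to $\{|\Im I|<s,\ |\Im\theta|<s\}$. The supremum of its modulus there is denoted by $|f|_s$.
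\end{enumerate}
Thus $\om=\nabla h$ is a bi-Lipschitz diffeomorphism of $\R^n$, and $|f_p(I)|\le|f|_se^{-s|p|}$.

For $k\in\R^n$, let $\Gamma=\hbar(\Z^n+k)$. The functions on $\R^n$ such that $\psi(\theta+2\pi m)=e^{2\pi ik\cdot m}\psi(\theta)$ for $m\in\Z^n$ form a Hilbert space with orthonormal basis $e_I=e^{iI\cdot\theta/\hbar}$, $I\in\Gamma$. We identify it with $\ell^2(\Gamma)$. Weyl quantization reads
\begin{equation}\label{weyl}
\Op(f)\,e_I=\sum_{p\in\Z^n}f_p\big(I+\tfrac12\hbar p\big)\,e_{I+\hbar p}.
\end{equation}
The operator
\[
H=H(k)=\Op(h+f)
\]
is self-adjoint, bounded from below, and has compact resolvent. The basic example is $-\frac12\hbar^2\Delta+V(\theta)$.

\begin{notation}
For $A\subset\R^n$, $\one_A$ is the orthogonal projector onto $\ell^2(\Gamma\cap A)$. It is a spectral projector of the quantum actions $-i\hbar\nabla$. The spectral projector of a self-adjoint operator $H$ for an interval $\Delta$ is written $\one_\Delta(H)$. The open ball of $\R^n$ with centre $I$ and radius $r$ is $\Ba(I,r)$.
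\end{notation}

\section{The general result}\label{general}

\begin{theorem}\label{thm1}
Let $E\in\R$ and $0<a<\frac1{2(n-2)}$. There exist $b=b(n,a)>0$ and $\eps_0=\eps_0(h,s,E,a)>0$ with the following property. If
\begin{equation}\label{regime}
|f|_s\le\eps\le\eps_0\qquad\text{and}\qquad\exp(-\eps^{-a})\le\hbar\le\eps^{n+3},
\end{equation}
then, for all $k\in[0,1]^n$ outside a set of measure at most $\exp(-\eps^{-a})$,
\begin{enumerate}[(a)]
\item for every normalized eigenfunction $\psi$ of $H(k)$ with eigenvalue at most $E$, there exists $I_\psi\in\R^n$ such that
\[
\norm{(1-\one_{\Ba(I_\psi,\eps^b)})\psi}\le\exp(-\eps^{-a});
\]
\item for all $A\subset\{h\le E\}$ and $A'\subset\R^n$ such that $\dist(A,A')\ge\eps^b$,
\[
\sup_{t\in\R}\ \norm{\one_{A'}\,e^{-itH(k)/\hbar}\,\one_A}\le\exp(-\eps^{-a}).
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{remlog}
The upper bound on $\hbar$ in \eqref{regime} is harmless, since $\eps$ can be replaced by $\max(\eps,\hbar^{1/(n+3)})$. In terms of $\hbar$ alone, the theorem applies as soon as
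\[
|f|_s\le|\log\hbar|^{-\beta}\quad\text{with }\beta>2(n-2).
\]
Indeed, one takes $\eps=|\log\hbar|^{-\beta}$ and $1/\beta<a<a_*$. The errors and the measure of the exceptional set are then $O(\hbar^\infty)$.
\end{remark}

\begin{remark}
Some values of $k$ have to be excluded. For $k=0$, the operator $-\frac12\hbar^2\Delta+V$ has a basis of real eigenfunctions, and these give the same weight to $I$ and $-I$. No genericity is required of $f$, and no arithmetic condition of $\hbar$.
\end{remark}

\section{Proof of Theorem \ref{thm1}}\label{proof}

\subsection{Conventions}

Fix $a<a_1<a_2<a_*$ and set
\[
\sigma=\tfrac1{10}\min(a_2,a_*-a_2),\quad b=\tfrac\sigma4,\quad
T=\exp(\eps^{-a_1}),\quad K=\lfloor\eps^{-a_2}\rfloor,\quad\zeta=\eps^\sigma .
\]
The letters $C,c$ denote positive constants depending only on $h,s,E,a,a_1,a_2$, and $\eps$ is always small enough. A number or an operator is \emph{negligible} if its norm is at most $Ce^{-cK}$, and \emph{moderate} if its norm is at most $CT^C$. By \eqref{regime}, every fixed power of $1/\hbar$ is $O(T^c)$ for every $c>0$. The product of a moderate quantity and a negligible one is negligible.

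We say that a self-adjoint operator $H'$ on $\ell^2(\Gamma)$ \emph{keeps $A$ in $A'$} if $(1-\one_{A'})e^{-itH'/\hbar}\one_A$ is negligible, uniformly for $|t|\le T$.

\begin{lemma}\label{duhamel}
Let $A\subset A'\subset D$ be bounded sets. Let $H',H''$ be self-adjoint, with $H'=\one_DH'\one_D$. Suppose that $(H''-H')\one_D$ is moderate and that $(H''-H')\one_{A'}$ is negligible. If $H'$ keeps $A$ in $A'$, so does $H''$.
\end{lemma}

\begin{proof}
The range of $e^{-itH'/\hbar}\one_A$ lies in that of $\one_D$. Hence $(H''-H')e^{-itH'/\hbar}\one_A$ is negligible for $|t|\le T$. Since $T/\hbar$ is moderate, Duhamel's formula shows that $(e^{-itH''/\hbar}-e^{-itH'/\hbar})\one_A$ is negligible.
\end{proof}

\subsection{Local normal forms}\label{secnf}

Fix a centre $I_*\in\{h\le E+4\}$, a radius $r\in[\eps^{n+1},\zeta^2]$ and a width $w\in\{s/2,s/8\}$. Since $a_2<1/2$,
\begin{equation}\label{small}
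\hbar K^3\le\sqrt\eps\,r .
\end{equation}
For $0<\rho\le1$ and a symbol $F=\sum F_p(I)e^{ip\cdot\theta}$, holomorphic in $I$, set
\[
\norm F_\rho=\sum_pe^{\rho w|p|}\sup_{I\in\C^n,\ |I-I_*|<\rho r}|F_p(I)|,\qquad
\Pi_\rho=\one_{\Ba(I_*,\rho r)},\qquad
\wh F=\Pi_{1/2}\Op(F^{\le K})\Pi_{1/2},
\]
where $F^{\le K}$ retains the harmonics $|p|\le K$. The finite matrix $\wh F$ satisfies $\norm{\wh F}\le\norm F_{1/2}$, and is self-adjoint if $F$ is real. By \eqref{weyl}, the symbol of $\frac1{i\hbar}[\Op(F^{\le K}),\Op(G^{\le K})]$ is
\begin{multline}\label{bracket}
\ad_FG=\frac1{i\hbar}\sum_{|p|,|p'|\le K}\Big(F_p(I+\tfrac12\hbar p')\,G_{p'}(I-\tfrac12\hbar p)\\
-F_p(I-\tfrac12\hbar p')\,G_{p'}(I+\tfrac12\hbar p)\Big)e^{i(p+p')\cdot\theta}.
\end{multline}
This truncated bracket is local in $I$, and it satisfies the estimates of a Banach scale (Appendix \ref{appA}). It does not satisfy the Jacobi identity, which will not be needed.

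A self-adjoint operator $H''$ is said to \emph{have the local symbol} $S$ if $H''\Pi_{1/2}$ is moderate and $(H''-\wh S)\Pi_{1/3}$ is negligible. For instance, $H$ has the local symbol $h+f$, and $\norm f_1\le C\eps$.

\begin{proposition}\label{nf}
Let $X_0(I)=\mathrm{const}+\Omega\cdot I$ have real coefficients bounded by $C$. Let the integer $1\le N\le K$ and $\gamma>0$ satisfy
\[
Nr\le\zeta\gamma,\qquad\text{and}\qquad\Omega\cdot p=0\ \text{ or }\ |\Omega\cdot p|\ge\gamma\quad\text{for all }|p|\le N .
\]
Call $p$ resonant if $|p|\le N$ and $\Omega\cdot p=0$. Let $B$ be a real symbol with $\norm B_1\le Cr^2$, and let $B^{\rm res}$ be the sum of its resonant harmonics.

Then there exist real symbols $Z,R$ and a unitary operator $U$, equal to the identity on $\ker\Pi_{1/2}$, such that
\begin{enumerate}[(i)]
\item $Z$ has only resonant harmonics, $\norm{Z-B^{\rm res}}_{1/2}\le C\zeta r^2$, and $\norm R_{1/4}+\norm{\wh R}\le Ce^{-cN}$;
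\item $\one_{A'}U\one_A$ is negligible whenever $\dist(A,A')\ge\sqrt\zeta\,r$;
\item $\big(U^*(\wh X_0+\wh Z+\wh R)U-\wh X_0-\wh B\big)\Pi_{1/3}$ is negligible.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The iteration.} We construct real symbols $S_j=X_0+Z_j+F_j$, $0\le j\le N+1$, starting from $Z_0=0$ and $F_0=B$. Let $F_j^{\rm nr}$ be the sum of the harmonics of $F_j$ with $|p|\le N$ and $\Omega\cdot p\neq0$. Multiplying each of them by $i/(\Omega\cdot p)$ gives a real symbol $Y_j$ with
\[
\ad_{Y_j}X_0=-F_j^{\rm nr},\qquad\norm{Y_j}_\rho\le\norm{F_j}_\rho/\gamma .
\]
For $0\le\tau\le1$ put $S_j(\tau)=\sum_{d=0}^K\frac{\tau^d}{d!}\ad_{Y_j}^dS_j$, and let $S_{j+1}=S_j(1)$. More precisely,
\[
Z_{j+1}=Z_j+F_j-F_j^{\rm nr},\qquad
F_{j+1}=\sum_{d=1}^K\frac{\ad_{Y_j}^d(Z_j+F_j)}{d!}-\sum_{d=1}^{K-1}\frac{\ad_{Y_j}^dF_j^{\rm nr}}{(d+1)!}.
\]
Write $x=r/\gamma$, so that $Nx\le\zeta$. We have $\norm{Z_1}_1\le Cr^2$, and \eqref{iter} with $\delta=1/4$ gives $\norm{F_1}_{3/4}\le C_1xr^2$.

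Now let $\delta=\frac1{4N}$ and $\rho_j=\frac34-(j-1)\delta$. We claim that
\begin{equation}\label{induc}
\phi_j:=\norm{F_j}_{\rho_j}\le2^{1-j}C_1xr^2\qquad(1\le j\le N+1).
\end{equation}
Assume this up to $j$. For the generator $Y_j$ and a loss $\delta$ or $\delta/2$, the geometric ratio in \eqref{iter} is at most
\[
\vartheta_j=CN^2x\phi_j/r^2\le CN^2x^2\le\tfrac12 .
\]
Since $\norm{Z_j-Z_1}_{\rho_j}+\phi_j\le2C_1xr^2$, the terms of $F_{j+1}$ containing $Z_j-Z_1$, $F_j$ or $F_j^{\rm nr}$ contribute at most $C\vartheta_jxr^2\le CN^2x^2\phi_j$ to $\phi_{j+1}$. The symbol $Z_1$ is controlled up to $\rho=1$, so \eqref{one} gives $\norm{\ad_{Y_j}Z_1}_{\rho_j-\delta/2}\le CNx\phi_j$. By \eqref{iter}, the terms containing $Z_1$ contribute at most twice this quantity. Therefore $\phi_{j+1}\le C\zeta\phi_j\le\phi_j/2$, which proves \eqref{induc}.

We have $\rho_{N+1}=1/2$. Let $Z$ be the resonant part of $Z_{N+1}$, and let $R=F_{N+1}+(Z_{N+1}-Z)$. The symbol $Z_{N+1}-Z$ has only harmonics $|p|>N$, and (i) follows. Note also that
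\begin{equation}\label{sumY}
\sum_j\norm{Y_j}_{1/2}\le C\zeta r .
\end{equation}

\emph{The unitary operator.} Put the $N+1$ steps end to end. We obtain a path $S(\tau)$, $0\le\tau\le N+1$, from $X_0+B$ to $X_0+Z+R$, and a piecewise constant generator $Y(\tau)$. Solve $i\hbar\,\partial_\tau U(\tau)=\wh Y(\tau)U(\tau)$ with $U(0)=1$, and set $U=U(N+1)$.

We use an exponential weight, as in \cite{CT}. Let $\Phi$ be the multiplication by $\exp(\dist(I,A)/\hbar K)$ on the range of $\Pi_{1/2}$. Then
\[
\norm{\Phi\wh Y\Phi^{-1}-\wh Y}\le\sum_{|p|\le K}(e^{|p|/K}-1)\sup_{\Ba(I_*,r/2)}|Y_p|\le C\norm Y_{1/2}/K .
\]
Gronwall's lemma and \eqref{sumY} give $\norm{\Phi U(\tau)\Phi^{-1}}\le\exp(C\zeta r/\hbar K)$. Hence
\[
\norm{\one_{A'}U(\tau)\one_A}\le\exp\big(-(\sqrt\zeta-C\zeta)r/\hbar K\big)\le e^{-K}
\]
by \eqref{small}. This is (ii), for every $U(\tau)$.

\emph{The conjugation.} On the $j$th step, $\partial_\tau S-\ad_YS=-\frac{\tau^K}{K!}\ad_{Y_j}^{K+1}S_j$. By \eqref{iter}, this has norm at most $CK2^{-K}$ at level $1/2$, and $\norm{\ad_YS}_{1/2}\le C$. Since $2\hbar K<r/10$,
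\[
\tfrac1{i\hbar}[\wh Y,\wh S]\,\Pi_{2/5}=\Op(\ad_YS)\,\Pi_{2/5},
\]
and the harmonics $|p|>K$ of $\ad_YS$ contribute a negligible operator. Thus $\mathcal E=\partial_\tau\wh S-\frac1{i\hbar}[\wh Y,\wh S]$ is moderate and $\mathcal E\Pi_{2/5}$ is negligible. By (ii), $\mathcal EU(\tau)\Pi_{1/3}$ is negligible. Integrating $\partial_\tau(U^*\wh SU)=U^*\mathcal EU$ gives (iii).
\end{proof}

Applying (ii), and then Lemma \ref{duhamel} with $H'=U^*(\wh X_0+\wh Z+\wh R)U$, we get the following result.

\begin{corollary}\label{transfer}
Suppose that $\wh X_0+\wh Z+\wh R$ keeps $\Ba(I_*,2\sqrt\zeta r)$ in $\Ba(I_*,r/5)$. Then every operator with local symbol $X_0+B$ keeps $\Ba(I_*,\sqrt\zeta r)$ in $\Ba(I_*,r/4)$.
\end{corollary}

\subsection{Traps}

\begin{proposition}\label{trap}
Let $H''$ have the real local symbol $g(I)+F(I,\theta)$. Suppose that $g,\nabla g,g''$ are bounded by $C$ on the complex ball $|I-I_*|<r$, that $g''\ge c\,\mathrm{Id}$ on $\Ba(I_*,r)$, and that, for some $\gamma>0$,
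\[
\norm F_1\le\zeta r^2,\qquad\nabla g(I_*)\in\gamma\Z^n,\qquad Kr\le\zeta\gamma .
\]
Then $H''$ keeps $\Ba(I_*,\sqrt\zeta r)$ in $\Ba(I_*,r/4)$.
\end{proposition}

\begin{proof}
Let $X_0$ be the first order Taylor polynomial of $g$ at $I_*$, and let $q=g-X_0$. On the real ball, $c|I-I_*|^2\le q(I)\le C|I-I_*|^2$. Apply Proposition \ref{nf} with $N=K$ and $B=q+F$. Then $\wh R$ is negligible, and $\wh Z$ commutes with the diagonal matrix $\wh X_0$. By Corollary \ref{transfer}, it is enough to show that $\wh Z$ keeps $\Ba(I_*,2\sqrt\zeta r)$ in $\Ba(I_*,r/5)$.

On the range of $\Pi_{1/2}$ we have $\wh Z=q(I)+W$, where $\norm W\le C\zeta r^2$ and $W$ only connects points at distance at most $\hbar K$. Now $q\le C\zeta r^2$ on $\Ba(I_*,3\sqrt\zeta r)$, while $q\ge cr^2$ outside $\Ba(I_*,r/6)$. Lemma \ref{proj} concludes.
\end{proof}

Set $\gamma_1=\zeta^{-3}\sqrt\eps$. We now show that two kinds of points are trapped.

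\begin{lemma}\label{nonres}
Let $I\in\Gamma$ with $h(I)\le E+3$. Suppose that $|\om(I)\cdot p|\ge\gamma_1$ for all $p\in\Z^n$ with $0<|p|\le1/\zeta$. Then $H$ keeps $\{I\}$ in $\Ba(I,\zeta^2)$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{nf} with centre $I$, radius $r=\sqrt\eps/\zeta$, width $s/2$, $N=\lfloor1/\zeta\rfloor$ and $\gamma=\gamma_1$. Here $X_0$ is the first order Taylor polynomial of $h$ at $I$, and $B=h-X_0+f$. Only $p=0$ is resonant, so $g=X_0+Z$ is a function of the actions. It satisfies $\norm{g-h}_{1/2}\le C\zeta r^2$, whence $g''=h''+O(\zeta)$ on the complex ball of radius $r/4$. Let $H_1=\wh g+\wh R$.

Take $J\in\Gamma\cap\Ba(I,2\sqrt\zeta r)$. By Dirichlet's theorem, there exist an integer $1\le l\le\eps^{-n}$ and $\Omega\in l^{-1}\Z^n$ with $|\Omega-\nabla g(J)|\le C\eps/l$. By convexity, $\Omega=\nabla g(J_*)$ for a real point $J_*$ with $|J_*-J|\le C\eps/l$.

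We now use the scale with centre $J_*$, radius $r'=\eps/(\zeta l)\in[\eps^{n+1},\sqrt\eps\,r]$ and width $s/8$. In this scale $H_1$ has the local symbol $g+R$, and the norm of $R$ at level $1$ is at most $Ce^{-c/\zeta}\le\zeta r'^2$. Moreover $Kr'\le\zeta/l$ and $|J-J_*|\le C\zeta r'$. By Proposition \ref{trap}, $H_1$ keeps $\{J\}$ in $\Ba(J,r')$.

The number of points $J$ is moderate, so $H_1$ keeps $\Ba(I,2\sqrt\zeta r)$ in $\Ba(I,r/5)$. Corollary \ref{transfer} concludes.
\end{proof}

\begin{lemma}\label{double}
Let $I\in\Gamma$ with $h(I)\le E+3$ and $|\om(I)|\ge\zeta$. Suppose that $|\om(I)\cdot p|\le\gamma_1$ and $|\om(I)\cdot p'|\le\gamma_1$ for two independent vectors $p,p'\in\Z^n$ of norm at most $C/\zeta$. Then $H$ keeps $\{I\}$ in $\Ba(I,\zeta^2)$.
\end{lemma}

\begin{proof}
Up to a permutation, the minor $\mathfrak d$ formed by the last two coordinates of $p$ and $p'$ is a nonzero integer. For $i\le n-2$, Cramer's rule gives $m_i\in\Z^n$, orthogonal to $p$ and $p'$, whose first $n-2$ coordinates are $(\mathfrak d\,\delta_{ij})_j$. One has $|m_i|\le C\zeta^{-2}$.

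Put $x_i=\om_i(I)/\mathfrak d$ and $\om'=\sum x_im_i$. Only the last two coordinates of $\om(I)-\om'$ can be nonzero, so $|\om(I)-\om'|\le C\gamma_1/\zeta=C\zeta^{-4}\sqrt\eps$. In particular $|\om'|\ge\zeta/2$. Hence the largest of the $|x_i|$, say $|x_1|$, lies in $[c\zeta^3,C]$.

Let $L=\lfloor\eps^{-a_*}\rfloor$. Dirichlet's theorem for the $n-3$ ratios $x_i/x_1$, $i\ge2$, gives integers $l_i$ with $1\le l_1\le L^{n-3}$ and $|l_1x_i/x_1-l_i|\le1/L$. Set
\[
\gamma=\frac{|x_1|}{l_1},\qquad\Omega=\frac{x_1}{l_1}\sum_il_im_i\in\gamma\Z^n,\qquad I_*=\om^{-1}(\Omega),\qquad r=\zeta^{-8}\frac\gamma L .
\]
Then $|\Omega-\om'|\le C\zeta^{-2}\gamma/L$. The value of $a_*$ enters through the inequality
\[
\sqrt\eps\le L^{2-n}\le C\zeta^{-3}\gamma/L=C\zeta^5r .
\]
It follows that $|I-I_*|\le C\zeta r$ and $\norm f_1\le C\eps\le\zeta r^2$. Since $a_2+9\sigma<a_*$, we have $Kr\le\zeta\gamma$, and therefore $r\le\zeta^2$. Proposition \ref{trap} applies with $g=h$ and $F=f$.
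\end{proof}

\subsection{Stability up to time $T$}

\begin{proposition}\label{finite}
If $I_0\in\Gamma$ and $h(I_0)\le E+2$, then $H$ keeps $\{I_0\}$ in $\Ba(I_0,C\zeta^{1/3})$.
\end{proposition}

\begin{proof}
Let $\psi_t=e^{-itH/\hbar}e_{I_0}$. Apply Lemma \ref{proj} to $H$, with $\mu=C\eps$ and $\lambda=h(I_0)\pm\zeta/4$. It shows that
\begin{equation}\label{energy}
\one_{\{|h-h(I_0)|\ge\zeta/2\}}\,\psi_t\quad\text{is negligible.}
\end{equation}
If $|\om(I_0)|\le\zeta^{1/3}$, then $h(I_0)\le\min h+C\zeta^{2/3}$. The set $\{h\le h(I_0)+\zeta\}$ then has diameter at most $C\zeta^{1/3}$, and we are done.

Suppose now that $|\om(I_0)|>\zeta^{1/3}$. Up to signs and a permutation of the coordinates, $\om_n(I_0)=\max_i|\om_i(I_0)|$. Take a prime $\ell\in(1/\zeta,3/\zeta]$. For $i<n$, choose integers $l_i^\pm$, not divisible by $\ell$, such that
\[
1\le\pm\Big(l_i^\pm-\ell\,\frac{\om_i(I_0)}{\om_n(I_0)}\Big)\le3 .
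\]
Define $p_i^\pm\in\Z^n$ by $p_i^\pm\cdot\om=\ell\om_i-l_i^\pm\om_n$. These vectors are primitive, and $1/\zeta<|p_i^\pm|\le C/\zeta$. Consider the following neighbourhood of $I_0$:
\[
D=\big\{I:\ |h(I)-h(I_0)|<\zeta,\quad p_i^+\cdot\om(I)<0<p_i^-\cdot\om(I)\ \text{ for all }i<n\big\}.
\]

We first check that $D\subset\Ba(I_0,C\sqrt\zeta)$. On $D$, the unit vector $\mathbf n=\om/|\om|$ varies by at most $C\zeta$. Let $I\in D$ and $v=I-I_0$, and suppose that $c_0|v|^2\ge4\zeta$. Convexity gives $\om(I_0)\cdot v\le-c_0|v|^2/4$ and $\om(I)\cdot v\ge c_0|v|^2/4$. Hence $(\mathbf n(I)-\mathbf n(I_0))\cdot v\ge c|v|^2$. This forces $|v|\le C\zeta$, a contradiction.

Let $\Sigma$ be the set of points of $\Gamma$ within distance $\hbar K$ of $\partial D$. We claim that $\langle e_I,\psi_t\rangle$ is negligible for $I\in\Sigma$ and $|t|\le T$. By \eqref{energy}, we may assume that $|h(I)-h(I_0)|<\zeta/2$. Then one of the $p_i^\pm$, call it $p$, satisfies $|p\cdot\om(I)|\le C\hbar K/\zeta\le\gamma_1$. Also $|\om(I)|\ge\zeta$. Every nonzero integer vector of norm at most $1/\zeta$ is independent of $p$. Therefore either Lemma \ref{nonres} or Lemma \ref{double} applies, and $H$ keeps $\{I\}$ in $\Ba(I,\zeta^2)$.

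On the other hand, $|p\cdot\om(I_0)|\ge\om_n(I_0)\ge c\zeta^{1/3}$, so that $|I-I_0|\ge c\zeta^{4/3}>\zeta^2$. Thus $\langle e_I,\psi_t\rangle=\langle e^{itH/\hbar}e_I,e_{I_0}\rangle$ is negligible, as claimed.

Up to a negligible operator, $[H,\one_D]$ equals $[\Op(f^{\le K}),\one_D]\one_\Sigma$. Since the cardinality of $\Sigma$ is moderate,
\[
\norm{(1-\one_D)\psi_t}\le\frac T\hbar\sup_{|t'|\le T}\norm{[H,\one_D]\psi_{t'}}
\]
is negligible for $|t|\le T$.
\end{proof}

\subsection{Close levels have the same velocity}

Let $V_j=\Op(\partial_{I_j}(h+f))$, $1\le j\le n$, be the velocity operators. They satisfy $\norm{V_j-\Op(\om_j)}\le C\eps$.

\begin{proposition}\label{flux}
For every $\eta>0$ there is a set $\mathcal X\subset[0,1]^n$, of measure at most $C\hbar^{-2n}\eps^{-2}\eta$, with the following property. Let $k\notin\mathcal X$, and let $\Delta\subset(-\infty,E+2]$ be a closed interval of length $\eta$. Then any two unit vectors $\varphi_\pm$ in the range of $\one_\Delta(H(k))$ satisfy
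\[
|\langle\varphi_+,V_j\varphi_+\rangle-\langle\varphi_-,V_j\varphi_-\rangle|<\eps\qquad(1\le j\le n).
\]
\end{proposition}

\begin{proof}
Identify $\ell^2(\Gamma)$ with $\ell^2(\Z^n)$. The domain of $H(k)$ is then independent of $k$. Let $\mathbf e_j$ be the $j$th basis vector of $\R^n$. By \eqref{weyl} and Taylor's formula,
\begin{equation}\label{taylor}
\norm{H(k+x\mathbf e_j)-H(k)-\hbar xV_j}\le C_0\hbar^2x^2\qquad(x\in\R).
\end{equation}
For every $k$, the operator $H(k)$ has at most $\mathcal N=C\hbar^{-n}$ eigenvalues in $(-\infty,E+2]$.

For $m\le\mathcal N$, let $S_m(k)$ be the sum of the $m$ lowest eigenvalues of $H(k)$. This is a continuous and $\Z^n$-periodic function of $k$. By Ky Fan's principle, it is the minimum of $\Tr(PH(k))$ over the orthogonal projectors $P$ of rank $m$ with range in the domain. Put $x=3\eta/(\hbar\eps)$ and
\[
D_{j,m}(k)=2C_0\mathcal N\hbar^2x^2-\big(S_m(k+x\mathbf e_j)+S_m(k-x\mathbf e_j)-2S_m(k)\big).
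\]
Use a minimizer at $k$ as a test projector at $k\pm x\mathbf e_j$. By \eqref{taylor}, this gives $D_{j,m}\ge0$. By periodicity, the mean of $D_{j,m}$ is $2C_0\mathcal N\hbar^2x^2=18C_0\mathcal N\eta^2/\eps^2$. Markov's inequality shows that $\mathcal X=\bigcup_{j,m}\{D_{j,m}\ge\eta\}$ has the announced measure.

Suppose now that $\langle\varphi_+,V_j\varphi_+\rangle-\langle\varphi_-,V_j\varphi_-\rangle\ge\eps$ for some $k,\Delta,\varphi_\pm,j$. Let $P_0$ be the spectral projector of $H(k)$ for the eigenvalues below $\Delta$, and let $m-1$ be its rank. The projectors $P_\pm=P_0+|\varphi_\pm\rangle\langle\varphi_\pm|$ have rank $m\le\mathcal N$, and $\Tr(P_\pm H(k))\le S_m(k)+\eta$. Test $P_-$ at $k+x\mathbf e_j$ and $P_+$ at $k-x\mathbf e_j$. By \eqref{taylor},
\[
D_{j,m}(k)\ge\hbar x\Tr\big((P_+-P_-)V_j\big)-2\eta\ge\hbar x\eps-2\eta=\eta .
\]
Hence $k\in\mathcal X$.
\end{proof}

\subsection{End of the proof}

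Take $\eta=T^{-1/2}$, so that $\mathcal X$ has measure at most $T^{-1/3}\le\exp(-\eps^{-a})$. Let $k\notin\mathcal X$. Let $H\psi=\lambda\psi$ with $\norm\psi=1$ and $\lambda\le E+1$. Define $I_\psi$ by
\[
\om_j(I_\psi)=\langle\psi,V_j\psi\rangle\qquad(1\le j\le n).
\]
Fix a real function $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi(0)=1$. For $I\in\Gamma$ with $h(I)\le E+2$, consider
\[
\varphi=\chi\Big(\frac{H-\lambda}\eta\Big)e_I=\int_\R\wh\chi(u)\,e^{iu(H-\lambda)/\eta}e_I\,du .
\]
Since $\langle\psi,\varphi\rangle=\langle\psi,e_I\rangle$, we have $|\langle\psi,e_I\rangle|\le\norm\varphi$. We compute the mean velocity of $\varphi$ in two ways.

First, $\varphi$ and $\psi$ lie in the range of $\one_{[\lambda-\eta/2,\lambda+\eta/2]}(H)$. Proposition \ref{flux} gives
\begin{equation}\label{v1}
|\langle\varphi,(\Op(\om_j)-\om_j(I_\psi))\varphi\rangle|\le C\eps\norm\varphi^2 .
\end{equation}
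Second, the values $|u|\le T^{1/2}$ in the integral correspond to times $|t|\le T$. Proposition \ref{finite} and the decay of $\wh\chi$ show that the part of $\varphi$ outside $\Ba(I,C\zeta^{1/3})$ has norm at most $CT^{-1/2}$. Moreover $\norm{\Op(\om_j)\varphi}\le C\norm\varphi$, because $|\om|^2\le C(h+C)$ and $\varphi$ has bounded energy. Therefore
\begin{equation}\label{v2}
|\langle\varphi,(\Op(\om_j)-\om_j(I))\varphi\rangle|\le C\zeta^{1/3}\norm\varphi^2+CT^{-1/2}\norm\varphi .
\end{equation}
Together, \eqref{v1} and \eqref{v2} give
\[
|I-I_\psi|\,\norm\varphi\le C\zeta^{1/3}\norm\varphi+CT^{-1/2}.
\]
Hence $|\langle\psi,e_I\rangle|\le CT^{-1/2}/\zeta$ as soon as $|I-I_\psi|\ge\frac12\zeta^{1/4}=\frac12\eps^b$. There are at most $C\hbar^{-n}$ such points $I$, and $\one_{\{h>E+2\}}\psi$ is negligible by Lemma \ref{proj}. Thus
\begin{equation}\label{loc}
\norm{(1-\one_{\Ba(I_\psi,\eps^b/2)})\psi}\le T^{-1/3},
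\end{equation}
which proves (a).

For (b), Lemma \ref{proj} shows that $\one_{(E+1,\infty)}(H)\one_A$ is negligible. Up to a negligible term, $\norm{\one_{A'}e^{-itH/\hbar}\one_A}$ is then bounded, for all $t$, by $\sum_\psi\norm{\one_{A'}\psi}\,\norm{\one_A\psi}$. The sum runs over an orthonormal basis of eigenfunctions with eigenvalues at most $E+1$. For each $\psi$, one of the sets $A,A'$ does not meet $\Ba(I_\psi,\eps^b/2)$. By \eqref{loc}, the sum is at most $C\hbar^{-n}T^{-1/3}\le T^{-1/4}$. This proves Theorem \ref{thm1}.\qed

\vspace{1cm}
\centerline{\Large\sc Applications to dynamics}
\medskip

Since Arnold's example \cite{Ar}, classical orbits drifting at the greatest speed allowed by Nekhoroshev theory have been constructed in \cite{Be,Zh}; see also \cite{LM} and, for analytic potentials, \cite{YL}. In Gevrey classes, a mechanism of synchronized kicks due to Herman, Marco and Sauzin gives drifting orbits \cite{MS} and even wandering domains \cite{LMS}.

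Theorem \ref{thm2} shows that a quantum particle does not follow such orbits when $\hbar$ is above the border. Theorem \ref{thm3} shows that it can do so below the border. This does not follow from the existence of a drifting orbit. A general orbit is shadowed by a wave packet only during a time of order $|\log\hbar|$, which would require $\hbar$ to be doubly exponentially small.

\section{Quantitative stability in periodic media}\label{media}

Let $\mathbf H$ be the Weyl quantization of $h+f$ on $L^2(\R^n)$, where $f$ is seen as a periodic function of $\theta\in\R^n$. In this setting $\one_A$ denotes the Fourier multiplier $\one_A(-i\hbar\nabla)$.

\begin{theorem}\label{thm2}
Under the assumptions of Theorem \ref{thm1}, let $A\subset\{h\le E\}$ and $\dist(A,A')\ge\eps^b$. Then, for every $\psi\in L^2(\R^n)$,
\[
\sup_{t\in\R}\ \norm{\one_{A'}e^{-it\mathbf H/\hbar}\one_A\psi}^2\le C_n\exp(-\eps^{-a})\,\norm{(1+|\theta|)^n\psi}^2 .
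\]
\end{theorem}

\begin{proof}
Let $\wh\psi$ be the unitary Fourier transform of $\psi$, and let $\psi_k=\sum_m\wh\psi(m+k)\,e_{\hbar(m+k)}$. The map $\psi\mapsto(\psi_k)_{k\in[0,1]^n}$ is unitary and turns $\mathbf H$ into the direct integral of the $H(k)$. Sobolev's inequality on each unit cube gives $\sup_k\norm{\psi_k}\le C_n\norm{(1+|\theta|)^n\psi}$. We use this bound on the exceptional set, and Theorem \ref{thm1}(b) on its complement.
\end{proof}

\section{Quantitative quantum Arnold diffusion}\label{diffusion}

\begin{theorem}\label{thm3}
Let $n\ge3$ and $h(I)=\frac12|I|^2$. There exist $s,C>0$ such that, for every small enough $\hbar$, one can find a perturbation $f$ with
\[
|f|_s\le C\,|\log\hbar|^{-2(n-2)},
\]
a time $t_*\le C\hbar^{-1/50}$, and two balls $A^\pm\subset\{h\le1\}$ with $\dist(A^-,A^+)\ge1/4$, for which
\begin{enumerate}[(a)]
\item there is a normalized Gaussian coherent state $\psi\in L^2(\R^n)$, centred at a point with $|\theta|\le C$, such that
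\[
\norm{(1-\one_{A^-})\psi}+\norm{(1-\one_{A^+})e^{-it_*\mathbf H/\hbar}\psi}\le\hbar^{1/6};
\]
\item for all $k\in[0,1]^n$ outside a set of measure at most $C\hbar^{1/3}$,
\[
\norm{\one_{A^+}e^{-it_*H(k)/\hbar}\one_{A^-}}\ge\tfrac12 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm1}(b) and Theorem \ref{thm2} are therefore false for every $a>\frac1{2(n-2)}$, and the exponent $2(n-2)$ of Remark \ref{remlog} cannot be lowered. Theorem \ref{thm1} applies to the same $f$ for larger values of the Planck constant, so the transition occurs for a single classical Hamiltonian. We do not treat the endpoint $a=a_*$. In the example, the width $s$ is a small constant depending on $n$, and $f$ is a potential plus a much smaller term which also depends on $I$.
\end{remark}

We use synchronized kicks, as in \cite{MS}. The two additional requirements are analyticity and polynomial growth of the linearized flow. In this section constants depend only on $n$. Set
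\[
M=\lceil2|\log\hbar|\rceil,\qquad\nu=M^{-(n-2)},\qquad d=n-1,
\]
and let $Q\in[\hbar^{-1/100},2\hbar^{-1/100}]$ be an integer multiple of $M^{n-3}$. We write $\theta=(x,\phi)$ and $I=(\xi,I_n)$ with $x,\xi\in\R^d$. All cut-off functions are taken $M$-regular in the sense of Appendix \ref{appC}.

\subsection{A drifting orbit}

We work in the region $|I|\le3$, $\xi_d\ge1/4$. Define
\[
v(\phi,\xi_d)=\nu(1+\beta\cos\phi),\qquad\beta=\sqrt{1-\kappa^2},\qquad\kappa=\frac{\xi_d}{\nu Q},\qquad v_0(\phi)=\nu(1+\cos\phi).
\]
For fixed $\xi_d$, a solution of $\dot\phi=v$ makes one turn in time $2\pi/(\nu\kappa)=2\pi Q/\xi_d$. Moreover
\begin{equation}\label{vbounds}
\tfrac12\nu\kappa^2\le v\le2\nu,\qquad|\partial_{\xi_d}v|\le C\nu\kappa^2\le Cv .
\end{equation}
The generating function $\xi\cdot x+J\phi+\nu(\phi+\beta\sin\phi)$ defines canonical coordinates $(X,\xi,\phi,J)$, in which
\[
J=I_n-v,\qquad X_i=x_i\quad(i<d),\qquad X_d=x_d+\nu\beta'(\xi_d)\sin\phi .
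\]
In these coordinates,
\[
H_0:=\tfrac12|I|^2-\tfrac12v^2=\tfrac12|\xi|^2+\tfrac12J^2+Jv .
\]
On the $(X,\xi)$ factor we also use the coordinates
\[
u_d=\tfrac12|\xi|^2,\quad y_d=\frac{X\cdot\xi}{|\xi|^2},\qquad u_i=\frac{\xi_i}{\xi_d},\quad y_i=\xi_d(X_i-\xi_iy_d)\quad(i<d).
\]
They are canonical because $y\cdot\mathrm du=X\cdot\mathrm d\xi$.

Let $\alpha\ge0$ be supported in $[-\frac12,\frac12]$, with $\int\alpha=1$. Let $\chi$ be equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and write $\chi(X)=\prod\chi(X_i)$. The \emph{kick} is
\[
\mathcal V(X,\xi)=-Q^{-1}\alpha(y_d)\,y_1\,\chi(X).
\]
Near $\{y_1=\dots=y_{d-1}=0,\ |\xi|=1\}$, the factor $\chi(X)$ equals $1$ wherever $\alpha(y_d)\ne0$. There, the only nonzero equations of motion of $u_d+\mathcal V$ are
\[
\dot y_d=1,\qquad\dot u_1=\alpha(y_d)/Q,\qquad\dot u_d=\alpha'(y_d)\,y_1/Q .
\]
A complete passage through the kick is thus a translation of $(y,u)$, which increases $u_1$ by $1/Q$.

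Define points $z_j\in2\pi\Z^d$ by $z_1=0$ and
\[
z_{j+1}-z_j=2\pi Q\,\big(j/Q,\ M^{-1},\dots,M^{-(n-3)},\ 1\big).
\]
Consider, for $\theta\in\R^n$, the non-periodic model
\[
H^\flat=H_0+\sum_{j=1}^Q\mathcal V(X-z_j,\xi).
\]
It has an orbit along which $J=0$, $|\xi|=1$ and $u_i=M^{1-i}$ for $1<i<d$, and which has the following further properties. It passes through $X=z_j$ at a time $t_j$, with $t_1=0$ and $\phi(0)=0$. One has $u_1=0$ before the first kick and $u_1=j/Q$ after the $j$th. If $\xi_d^{(j)}$ is the value of $\xi_d$ after the $j$th kick, then
\begin{equation}\label{orbit}
t_{j+1}-t_j=2\pi Q/\xi_d^{(j)},\qquad X(t)-z_j=(t-t_j)\,\xi(t)\quad\text{for }|t-t_j|\le Q .
\end{equation}
We follow this orbit for $-1\le t\le t_Q+1$, that is, during a time $t_*\le CQ^2$. Along it, $X_d$ increases, $\xi_d$ is non-increasing in $[\frac12,1]$, and $\xi_1$ goes from $0$ to a value at least $\frac12$.

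The next lemma says that the angle $\phi$ is a clock for the kicks.

\begin{lemma}\label{clock}
Along the orbit, if $|\phi(t)-2\pi(j-1)|\le2$, then $\nu^{-1}\tan(\phi(t)/2)=t-t_j+O(Q^{-3/4})$.
\end{lemma}

\begin{proof}
Let $t_j'$ be the time at which $\phi=2\pi(j-1)$. We show by induction that $|t_j'-t_j|\le Cj(\nu Q)^{-2}$. The function $\Theta(\phi)=\int\mathrm d\phi/v(\phi,\xi_d^{(j)})$ increases by $t_{j+1}-t_j$ in one turn. Its time derivative is $v(\phi,\xi_d)/v(\phi,\xi_d^{(j)})$. This ratio equals $1$ between the kicks $j$ and $j+1$, and is $1+O(1/Q)$ on $[t_j-1,t_{j+1}+1]$ by \eqref{vbounds}. Hence
\[
t_{j+1}'-t_{j+1}=t_j'-t_j+O(1/Q).
\]
Consequently $\cos\phi\ge0$ at times within distance $1$ of $t_j$ or $t_{j+1}$. At such times the ratio is $1+O((\nu Q)^{-2})$, so the error $O(1/Q)$ improves to $O((\nu Q)^{-2})$. This completes the induction.

For $|\phi-2\pi(j-1)|\le2$, the time derivative of $\nu^{-1}\tan(\phi/2)$ is $v/v_0=1+O((\nu Q)^{-2})$. The lemma follows, since $j\le Q$ and $1/\nu$ is bounded by a power of $\log Q$.
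\end{proof}

\begin{lemma}\label{tame}
Along the orbit, the linearized flow of $H^\flat$ is $O(Q^{10})$.
\end{lemma}

\begin{proof}
Consider first the Hamiltonian $\frac12|\xi|^2+\sum_j\mathcal V(X-z_j,\xi)$. In the coordinates $(y,u)$ centred at $z_j$, free flights and complete kicks are translations. Moving the centre to $z_{j+1}$ is the shear
\[
(y,u)\mapsto\big(y-\nabla_u((z_{j+1}-z_j)\cdot\xi),\ u\big),
\]
whose derivative is $O(Q)$. Shears of this form add up. Between two times outside the kicks, the linearized flow in the variables $(X,\xi)$ is therefore block triangular, with bounded diagonal blocks and an off-diagonal block $O(Q^2)$. An incomplete kick at either end costs a bounded factor. So the linearized flow is $O(Q^2)$ between any two times.

For $H^\flat$, the linearized system at $J=0$ is triangular:
\begin{itemize}
\item $\delta\dot J=-\partial_\phi v\,\delta J$;
\item $(\delta X,\delta\xi)$ solves the previous linear system with the source $\partial_{\xi_d}v\,\delta J$;
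\item $\delta\dot\phi=\partial_\phi v\,\delta\phi+\delta J+\partial_{\xi_d}v\,\delta\xi_d$.
\end{itemize}
By \eqref{vbounds}, $\frac{\mathrm d}{\mathrm dt}\log v=\partial_\phi v+O(|\dot\xi_d|)$. Hence $\exp(\pm\int\partial_\phi v\,\mathrm dt)=O(Q^2)$ on every time interval. Since $t_*\le CQ^2$, we get successively $\delta J=O(Q^2)$, $(\delta X,\delta\xi)=O(Q^6)$ and $\delta\phi=O(Q^{10})$. The return to the variables $(\theta,I)$ costs a bounded factor.
\end{proof}

\subsection{An analytic periodic Hamiltonian}

A periodic Hamiltonian has a kick at every point of $2\pi\Z^d$. We have to switch off the unwanted kicks met by the orbit. For $X\in[-2,2]^d$ and $\phi\in[-2,2]$, set
\[
g=\operatorname{sinc}\Big(\frac{\xi_d\,\nu^{-1}\tan(\phi/2)-X_d}{2M^{n-3}}\Big)\prod_{1<i<d}\mathcal D(X_i-M^{1-i}X_d),\qquad
\mathcal D(y)=\frac1M\sum_{m=0}^{M-1}\cos my,
\]
where $\operatorname{sinc}y=\sin y/y$. Fix a real polynomial $\wp$ with $\wp(0)=0$ and $\wp(1)=1$, whose derivative vanishes to order $300$ at $0$ and at $1$. Let $\chi_1(I)$ be a cut-off supported in $\{|I|\le3,\ \xi_d\ge\frac14\}$ and equal to $1$ near $\{|\xi|=1,\ \xi_d\ge\frac12,\ |I_n|\le1\}$. Define
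\[
\Psi=Q\,\chi_1(I)\Big(\tfrac12(v_0^2-v^2)+\mathcal V(X,\xi)\,\chi(\phi)\,\wp(g)\Big),\qquad
H^\sharp=\tfrac12|I|^2-\tfrac12v_0^2+Q^{-1}\Psi,
\]
where the last term of $\Psi$ is extended $2\pi$-periodically in $(X,\phi)$.

\begin{lemma}\label{jets}
Along the orbit, $H^\sharp-H^\flat$ and its derivatives of order at most $2$ are $O(\hbar^2)$.
\end{lemma}

\begin{proof}
Consider a time at which $(X,\phi)\in[-2,2]^n$ modulo $2\pi$. At all other times both Hamiltonians coincide locally with $H_0$, since $\phi=O(\nu)$ modulo $2\pi$ when $X-z_j\in[-2,2]^d$. Let $X^\circ\in[-2,2]^d$ represent $X$, and let $j$ be as in Lemma \ref{clock}. By \eqref{orbit}, there is an integer $l$ such that
\[
(t-t_j)\,\xi_d=X_d^\circ+2\pi l,\qquad X_i^\circ-M^{1-i}X_d^\circ\equiv2\pi lM^{1-i}\pmod{2\pi}\quad(1<i<d).
\]
Hence, by Lemma \ref{clock},
\[
g=\operatorname{sinc}\Big(\frac{\pi l}{M^{n-3}}\Big)\prod_{m=1}^{n-3}\mathcal D\Big(\frac{2\pi l}{M^m}\Big)+O(Q^{-3/4}).
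\]
The main term is $1$ if $l=0$. It is $0$ otherwise. Indeed, either $M^{n-3}$ divides $l$ and the first factor vanishes, or the least $m$ with $M^m\nmid l$ gives a vanishing factor $\mathcal D$. The first two derivatives of $g$ and of the cut-offs are $O(M^2)$. Up to an error whose $2$-jet is $O(Q^{-200})=O(\hbar^2)$, we may therefore replace $\wp(g)$ by the constant $\delta_{l0}$.

Finally, since $0\le\xi_i\le\xi_d$, we have $l=0$ exactly when $X-z_j\in[-2,2]^d$. In that case $X^\circ=X-z_j$, and $\chi(\phi)=1$ nearby. So the kicks which remain are those of $H^\flat$.
\end{proof}

The function $g$ is bounded by $Ce^{CM(|\Im\theta|+|\Im I|)}$ on a fixed complex neighbourhood of the support of the cut-offs. Here we use $\nu M^{n-3}=1/M$, which is the reason for the choice of $\nu$. The functions $X$, $y$ and $Q(v_0^2-v^2)$ are holomorphic and uniformly bounded near the relevant supports. By Lemma \ref{smooth}(i), $\Psi$ is $M$-regular.

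Let $\widetilde\Psi$ be given by Lemma \ref{smooth}(ii), and set
\[
f=-\tfrac12\nu^2(1+\cos\phi)^2+Q^{-1}\widetilde\Psi .
\]
We have $Q^{-1}\le Ce^{-M/200}$. Choosing $s$ so that $C_2s=1/400$, we get
\[
|f|_s\le C\nu^2+CM^{2n}e^{-M/400}\le C|\log\hbar|^{-2(n-2)}.
\]
Since $e^{-M}\le\hbar^2$, Lemma \ref{jets} remains true with $h+f$ in place of $H^\sharp$.

\subsection{End of the proof}

Let $I^-$ and $I^+$ be the initial and final actions of the orbit, and let $A^\pm=\Ba(I^\pm,1/8)$. Let $\psi$ be the coherent state centred at the initial point. Apply Lemma \ref{coherent} with $\Lambda=CQ^{10}$ and $\eta=C\hbar^2$. Together with Chebyshev's inequality, it bounds the left-hand side of (a) by $CQ^{32}\hbar^{1/2}\le C\hbar^{0.18}\le\hbar^{1/6}$.

With the notation of the proof of Theorem \ref{thm2}, $\norm{\psi_k}^2$ is a Riemann sum for a Gaussian of width $\hbar^{-1/2}$. It therefore tends to $1$ uniformly in $k$. By (a) and Markov's inequality, outside a set of measure $C\hbar^{1/3}$, both $(1-\one_{A^-})\psi_k$ and $(1-\one_{A^+})e^{-it_*H(k)/\hbar}\psi_k$ have norm at most $1/8$. This gives (b).\qed

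\appendix

\section{Estimating truncated brackets}\label{appA}

We use the notation of Section \ref{secnf}. The second estimate is the local analogue of \cite[Lemma B.1]{PS}.

\begin{lemma}
If $\delta,\delta'\ge\hbar K/r$ and $\rho+\delta,\rho+\delta'\le1$, then
\begin{equation}\label{one}
\norm{\ad_FG}_\rho\le\frac C{r\delta\delta'}\norm F_{\rho+\delta}\norm G_{\rho+\delta'} .
\end{equation}
If $\frac1{8K}\le\delta<\rho\le1$ and $1\le d\le K+1$, then
\begin{equation}\label{iter}
\frac1{d!}\norm{\ad_F^dG}_{\rho-\delta}\le\Big(\frac{C\norm F_\rho}{r\delta^2}\Big)^d\norm G_\rho .
\end{equation}
\end{lemma}

\begin{proof}
The difference in \eqref{bracket} equals
\[
\int_{-1}^1\frac{\mathrm d}{\mathrm du}\Big(F_p(I+\tfrac u2\hbar p')\,G_{p'}(I-\tfrac u2\hbar p)\Big)\mathrm du .
\]
The shifts are at most $\frac12r\min(\delta,\delta')$. By Cauchy's inequality, the $(p,p')$ term of \eqref{bracket} is bounded at level $\rho$ by $\frac2r\big(\frac{|p'|}\delta+\frac{|p|}{\delta'}\big)\sup|F_p|\sup|G_{p'}|$, the suprema being taken at levels $\rho+\delta$ and $\rho+\delta'$. Now \eqref{one} follows from $|p|\le e^{\delta w|p|}/(\delta w)$ and the same inequality for $p'$ and $\delta'$.

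For \eqref{iter}, estimate the $i$th bracket at level $\rho-\frac\delta2-\frac{i\delta}{2d}$. This is allowed since $\frac\delta{2d}\ge\hbar K/r$, by \eqref{small}. Each bracket costs a factor $4Cd\norm F_\rho/(r\delta^2)$, and $d^d\le e^dd!$.
\end{proof}

\section{Estimating spectral projectors}

\begin{lemma}\label{proj}
Let $\Gamma'\subset\Gamma$, and let $\mathsf Q=q(I)+W$ on $\ell^2(\Gamma')$, with $q$ real, $W$ self-adjoint and $\norm W\le\mu$. Let $\mu'$ be the supremum of $\norm{\one_XW\one_{X'}}$ over the sets with $\dist(X,X')>\hbar K$. Let $\lambda\in\R$ and $A_\pm\subset\Gamma'$. Suppose that $\pm(q-\lambda)\ge2\mu$ at the points of $\Gamma'$ within distance $\hbar K^2$ of $A_\pm$. Then
\[
\norm{\one_{A_+}\one_{(-\infty,\lambda]}(\mathsf Q)}\le2^{-K}+\frac{\mu'}\mu,\qquad
\norm{\one_{A_-}\one_{[\lambda,\infty)}(\mathsf Q)}\le2^{-K}+\frac{\mu'}\mu .
\]
Consequently $\norm{\one_{A_+}e^{it\mathsf Q}\one_{A_-}}\le2(2^{-K}+\mu'/\mu)$ for all $t\in\R$.
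\end{lemma}

For $\mathsf Q=H$ and $\mu=C\eps$, the ratio $\mu'/\mu$ is negligible.

\begin{proof}
Let $P=\one_{(-\infty,\lambda]}(\mathsf Q)$ and $A_j=\{I\in\Gamma':\dist(I,A_+)\le j\hbar K\}$. For $j\le K$, differentiating $e^{-uq}\one_{A_j}e^{u\mathsf Q}P$ in $u$ gives
\[
\one_{A_j}P=-\int_0^\infty e^{-uq}\one_{A_j}\,WP\,e^{u\mathsf Q}P\,\mathrm du .
\]
Hence
\[
\norm{\one_{A_j}P}\le\frac{\norm{\one_{A_j}WP}}{2\mu}\le\frac12\norm{\one_{A_{j+1}}P}+\frac{\mu'}{2\mu}.
\]
The first inequality follows by iteration, and the second one by changing signs.
\end{proof}

\section{Cut-offs and analytic smoothing}\label{appC}

A function $F$, depending on a large integer $M$, is called \emph{$M$-regular} if $|\partial^\gamma F|\le C(CM)^{|\gamma|}$ for all $|\gamma|\le M$. Given a compact subset of an open set, there is an $M$-regular cut-off with values in $[0,1]$, equal to $1$ near the compact set and supported in the open set \cite[Theorem 1.4.2]{Ho}. By Leibniz's rule, the product of two $M$-regular functions is $M$-regular.

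\begin{lemma}\label{smooth}
\begin{enumerate}[(i)]
\item Let $G$ and $\Theta$ be holomorphic on a fixed complex neighbourhood of a real compact set. Suppose that $|G(z)|\le Ce^{CM|\Im z|}$, and that $\Theta$ is bounded by $C$ and real on real points. If $F$ is $M$-regular, then $G$ and $F\circ\Theta$ are $M$-regular on the compact set.
\item Let $\Psi$ be real and $M$-regular on $\R^n\times\T^n$, with support in a fixed compact set. There are a constant $C_2$ and a real entire function $\widetilde\Psi$ on $\R^n\times\T^n$ such that, for $M$ large and all $s>0$,
\[
\norm{\Psi-\widetilde\Psi}_{C^2}\le e^{-M},\qquad|\widetilde\Psi|_s\le CM^{2n}e^{C_2sM}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) At a real point $z_0$, replace $F$ by its Taylor polynomial of degree $M$ at $\Theta(z_0)$. Both functions are then holomorphic and bounded by $Ce^{CM|z-z_0|}$ on a fixed ball around $z_0$. Apply Cauchy's inequality on the polydisc of radius $c|\gamma|/M$.

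(ii) The Fourier transform of $\Psi$ at $\varpi\in\R^n\times\Z^n$ is bounded by $C\min\big(1,(C'M/|\varpi|)^M\big)$. Define $\widetilde\Psi$ by retaining the frequencies $|\varpi|\le e^2C'M$. The discarded part has $C^2$ norm at most $CM^{2n+2}e^{-2M}$. The second bound holds with $C_2=2e^2C'$.
\end{proof}

\section{Coherent states}

The following is a variant of the standard propagation estimate \cite{CR}. We use the Weyl calculus and the metaplectic representation as in \cite{Zw}.

\begin{lemma}\label{coherent}
Let $h=\frac12|I|^2$ and $|f|_s\le1$. Let $z(t)=(\theta(t),I(t))$, $0\le t\le t_*$, be an orbit of a smooth Hamiltonian $H^\flat$, whose linearized flow $F(t)$ satisfies $\norm{F(t)}\le\Lambda$. Suppose that $|\partial^\gamma(h+f-H^\flat)(z(t))|\le\eta$ for $|\gamma|\le2$. Let $\psi$ be the coherent state centred at $z(0)$.

Then there are normalized Gaussians $\psi_t$, with $\psi_0=\psi$, such that
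\[
\norm{e^{-it\mathbf H/\hbar}\psi-\psi_t}\le Ct\Lambda^3\big(\hbar^{1/2}+\eta/\hbar\big),\qquad
\norm{(-i\hbar\nabla-I(t))\psi_t}\le C\Lambda\hbar^{1/2},
\]
where $C$ depends only on $n$ and $s$.
\end{lemma}

\begin{proof}
Let $H_2(t)$ be the second order Taylor polynomial of $H^\flat$ at $z(t)$. Let $\psi_t$ solve the Schr\"odinger equation of $H_2(t)$ with $\psi_0=\psi$. After the unitary transformation implementing $z=z(t)+\sqrt\hbar\,Z$, the state $\psi_t$ becomes, up to a phase, $\mathcal M(F(t))g_0$. Here $g_0$ is the standard Gaussian and $\mathcal M$ is the metaplectic representation. Let $\Op_1$ be the Weyl quantization with $\hbar=1$. For $|\gamma|\le3$,
\[
\norm{\Op_1(Z^\gamma)\mathcal M(F)g_0}=\norm{\Op_1((FZ)^\gamma)g_0}\le C\Lambda^{|\gamma|}.
\]
The case $|\gamma|=1$ gives the second estimate.

By Taylor's formula, the symbol $(h+f-H_2(t))(z(t)+\sqrt\hbar Z)$ and each of its derivatives in $Z$ are $O\big((\hbar^{3/2}+\eta)(1+|Z|)^3\big)$. By the Calder\'on--Vaillancourt theorem and the composition calculus, its quantization applied to a function $g$ has norm at most $C(\hbar^{3/2}+\eta)\sum_{|\gamma|\le3}\norm{\Op_1(Z^\gamma)g}$. Duhamel's formula gives the first estimate.
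\end{proof}

\end{document}
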